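\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\G}{\mathbb G}
\newcommand{\Hei}{\mathbb H}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Om}{\Omega}
\newcommand{\dO}{d_\Omega}
\newcommand{\one}{\mathbf 1}
\newcommand{\diam}{\operatorname{diam}}

\title{Harmonic measure, perimeter and Dahlberg's theorem for sub-Laplacians on Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Using the heat semigroup and pseudo-Poincar\'e inequalities, in the spirit of M.~Ledoux \cite{Led} and of F.~Baudoin and B.~Kim \cite{BK}, we determine the Carnot groups in which Dahlberg's theorem on harmonic measure holds. If the first Heisenberg group is not a quotient of the group, the harmonic measure of every chord-arc domain, and so of every intrinsic Lipschitz domain, is an $A_\infty$ weight with respect to the perimeter. In every other Carnot group there is an intrinsic Lipschitz domain whose harmonic measure is singular. In particular the theorem is true in the Heisenberg groups $\Hei^n$, $n\ge2$, and false in $\Hei^1$.
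\end{abstract}

\tableofcontents

\section{Introduction and framework}

Let $\G$ be a Carnot group with Lie algebra $V_1\oplus\dots\oplus V_s$, dilations $\delta_r$ and homogeneous dimension $Q$. We fix a scalar product on $V_1$ and an orthonormal basis $X_1,\dots,X_m$, $m\ge 2$, of left-invariant fields, and we set
\[
L=\sum_{i=1}^m X_i^2,\qquad \nabla f=(X_1f,\dots,X_mf).
\]
The array of all horizontal derivatives of order $k$ is written $\nabla^kf$. We denote by $d$ the Carnot--Carath\'eodory distance, by $B(x,r)$ its open balls, by $B(r)$ the ball centered at the identity $0$, and by $|E|$ the Haar measure of $E$.

Let $\Om\subsetneq\G$ be a nonempty open set and let $\dO(z)=d(z,\partial\Om)$. A function $u$ is harmonic if $Lu=0$. The harmonic measure $\omega^z$ is the exit distribution from $\Om$ of the diffusion generated by $L$ and started at $z$. We shall use the following hypotheses, in which $M\ge1$ is a constant, $x\in\partial\Om$ and $0<r<\diam\Om\le\infty$.

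\begin{itemize}
\item[(D.1)] Each of the sets $B(x,r)\cap\Om$ and $B(x,r)\setminus\Om$ contains a ball of radius $r/M$.
\item[(D.2)] $M^{-1}r^{Q-1}\le \mathcal H^{Q-1}(\partial\Om\cap B(x,r))\le Mr^{Q-1}$.
\item[(D.3)] Any $z,z'\in\Om$ are joined in $\Om$ by a curve of length at most $Md(z,z')$ whose points $y$ satisfy $M\dO(y)\ge\min(d(y,z),d(y,z'))$.
\end{itemize}

When all three hold, $\Om$ is a \emph{chord-arc domain}, that is, an NTA domain with Ahlfors regular boundary. Under (D.1) and (D.2) the set $\Om$ has locally finite perimeter, and we write
\[
\nabla\one_\Om=\nu\,\sigma,\qquad |\nu|=1 .
\]
The perimeter measure $\sigma$ is comparable to $\mathcal H^{Q-1}$ on $\partial\Om$. The upper bound comes from a covering argument and the lower bound from the relative isoperimetric inequality \cite{GN}.

For $z\in\G$, let $\bar z\in V_1$ be the horizontal component of $\log z$.

\begin{definition}[see \cite{FS}]
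Let $X\in V_1$ be a unit vector and $W=\{w: X\cdot\bar w=0\}$. An \emph{intrinsic Lipschitz domain} is a set $\Om=\{w\exp(tX): w\in W,\ t>\varphi(w)\}$, with $\varphi:W\to\R$ continuous, such that for some $\kappa>0$ the balls $B(x\exp(tX),\kappa|t|)$, $x\in\partial\Om$, $t\ne0$, do not meet $\partial\Om$.
\end{definition}

\begin{definition}
We write $\omega\in A_\infty(\sigma)$ if there are $C,\theta>0$ such that
\[
C^{-1}\left(\frac{\sigma(E)}{\sigma(B)}\right)^{1/\theta}\le\frac{\omega^z(E)}{\omega^z(B)}\le C\left(\frac{\sigma(E)}{\sigma(B)}\right)^{\theta}
\]
for every ball $B=B(x,r)$ with $x\in\partial\Om$, every Borel set $E\subset B$ and every $z\in\Om\setminus B(x,Cr)$.
\end{definition}

This property implies that $\omega^z$ and $\sigma$ are mutually absolutely continuous, with a Poisson kernel that satisfies a reverse H\"older inequality. In Euclidean space it was proved for Lipschitz domains by Dahlberg \cite{Dah}, and for chord-arc domains by David and Jerison \cite{DJ} and by Semmes \cite{Sem}. For sub-Laplacians, Capogna and Garofalo \cite{CG1} developed the potential theory of NTA domains. Capogna, Garofalo and Nhieu \cite{CGN1,CGN2} obtained Dahlberg's theorem for smooth NTA domains with a uniform outer ball condition. For nonsmooth boundaries, Orponen and Villa \cite{OV} solved the $L^2$ Dirichlet problem in the flag domains of $\Hei^1$, which are intrinsic Lipschitz domains invariant under the center. To our knowledge, the case of general intrinsic Lipschitz domains has remained open in every Heisenberg group.

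The purpose of this paper is to settle the question in all Carnot groups. Following \cite{LNPV}, we call $\G$ \emph{hypergenerated} if $[P,P]=V_2$ for every hyperplane $P\subset V_1$. This is equivalent to saying that no surjective homomorphism $\G\to\Hei^1$ commutes with the dilations (see Section \ref{sec:sing}).

\begin{theorem}\label{main}
The following assertions are equivalent:
\begin{itemize}
\item[(1)] $\G$ is hypergenerated.
\item[(2)] $\omega\in A_\infty(\sigma)$ for every chord-arc domain of $\G$.
\item[(3)] There is no intrinsic Lipschitz domain of $\G$ for which $\omega^z$ and $\sigma$ are mutually singular.
\end{itemize}
\end{theorem}

The proof is organized around the flatness of the boundary. A \emph{vertical half-space} is a set $H=\{\ell>0\}$, where $\ell(z)=n\cdot\bar z-c$ and $|n|=1$. For $x\in\partial\Om$ we put
\[
\gamma(x,r)=\min\left\{r^{-Q}\,|(\Om\triangle H)\cap B(x,r)| \ :\ H=\{\ell>0\},\ |\ell(x)|\le r/2\right\}.
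\]
We say that $\Om$ has \emph{square summable flatness} if, for some $M'$,
\begin{equation}\label{F}
\sum_{r\in2^{\mathbb Z},\ r\le R}\ \int_{B(x_0,R)}\gamma(x,r)^2\,d\sigma(x)\le M'R^{Q-1},\qquad x_0\in\partial\Om,\ R>0 .
\end{equation}

In Section 2 we prove a criterion that requires no assumption on the group.

\begin{theorem}\label{thmA}
In any Carnot group, a chord-arc domain with square summable flatness satisfies $\omega\in A_\infty(\sigma)$.
\end{theorem}

The proof uses a regularized distance to the boundary, built from $P_t\one_{\G\setminus\Om}$ where $P_t=e^{tL}$, and an integrated Bochner identity. The use of regularized distances in the study of harmonic measure comes from David, Feneuil and Mayboroda \cite{DFM}; see also \cite{Fen}.

In Section 3 we show that the criterion is automatically met in hypergenerated groups.

\begin{theorem}\label{thmB}
If $\G$ is hypergenerated, every open set satisfying \emph{(D.1)} and \emph{(D.2)} has square summable flatness.
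\end{theorem}

This is where we use the method of \cite{Led} and \cite{BK}, in which the symmetry of $P_t$ and the estimate of $f-P_tf$ by $\sqrt t\,|\nabla f|$ turn information on the heat flow into information on the perimeter. We apply it to the vector measure $\nu\sigma$, at all scales at once. For intrinsic Lipschitz graphs in $\Hei^n$, $n\ge2$, the corresponding estimate for $\beta$-numbers is due to Chousionis, Li and Young \cite{CLY1}, by a different method. Sets satisfying (D.1) and (D.2) in $\Hei^n$ were studied in \cite{FOR}.

Section 4 deals with the remaining groups.

\begin{theorem}\label{thmC}
If $\G$ is not hypergenerated, it contains an intrinsic Lipschitz domain $\Om$ such that $\omega^z\perp\sigma$ for every $z\in\Om$.
\end{theorem}

We superpose long and shallow corrugations, a device due to Naor and Young \cite{NY} which was used in \cite{CLY2} to disprove the $L^2$ boundedness of the Riesz transform on intrinsic Lipschitz graphs. The new point is an estimate of their effect on harmonic measure. Theorems \ref{thmA} and \ref{thmC} have counterparts for the heat equation, due respectively to Lewis and Murray \cite{LM} and to Kaufman and Wu \cite{KW}.

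We end with some examples. Euclidean spaces and all groups of Heisenberg type other than $\Hei^1$ are hypergenerated. The groups $\Hei^1\times\R^k$, the Engel group and the free Carnot groups of step at least two are not.

Intrinsic Lipschitz domains are chord-arc. Indeed, (D.1) follows from the definition and (D.2) is proved in \cite{FS}. For (D.3), move $z$ and $z'$ along $X$ for a time $t=Cd(z,z')$. By homogeneity, if $C$ is large the endpoints are at distance less than $\kappa t/2$, and we join them by a geodesic. Theorem \ref{main} is therefore a consequence of Theorems \ref{thmA}, \ref{thmB} and \ref{thmC}.

Theorem \ref{thmA} also applies to domains with characteristic points and no outer ball condition, including those of $\Hei^1$.

\begin{proposition}\label{smooth}
In a Carnot group of step two, every bounded domain of Euclidean class $C^{1,1}$ satisfies $\omega\in A_\infty(\sigma)$.
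\end{proposition}

\section{The case of square summable flatness}

In this section $\G$ is arbitrary and, until Section \ref{sec:smooth}, $\Om$ satisfies (D.1), (D.2) and \eqref{F}. The constants in $\lesssim$ and $\simeq$ depend on $\G$, $M$ and $M'$.

We have $P_tf(z)=\int p_t(y^{-1}z)f(y)\,dy$, where $p_t(z)=p_t(z^{-1})=t^{-Q/2}p_1(\delta_{1/\sqrt t}z)$. The following bounds are classical \cite{VSC}:
\begin{equation}\label{gauss}
p_t(z)\ge c\,t^{-Q/2}e^{-Cd(0,z)^2/t},\qquad |\nabla^kp_t(z)|\le C_k\,t^{-(Q+k)/2}e^{-c\,d(0,z)^2/t},\quad k\ge0 .
\end{equation}
We also need an elementary comparison. For vertical half-spaces $H=\{\ell>0\}$ and $H'=\{\ell'>0\}$ with normals $n$ and $n'$,
\begin{equation}\label{half}
r^{-Q}|(H\triangle H')\cap B(x,r)|\lesssim |n-n'|+|\ell(x)-\ell'(x)|/r ,
\end{equation}
and the reverse inequality holds when $|\ell(x)|,|\ell'(x)|\le r/2$. Both reduce to the Euclidean case, because the image under $z\mapsto\bar z$ of the Haar measure of $B(1)$ has a bounded density which is bounded below on $\{|\bar z|\le 3/4\}$.

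\subsection{A regularized distance}

The horizontal component of the diffusion is a Euclidean Brownian motion. Hence, if $H=\{\ell>0\}$, the function $P_t\one_{\G\setminus H}$ is a fixed Gaussian tail evaluated at $\ell/\sqrt t$. There is thus an absolute constant $c_0$ such that $c_0\int_0^\infty P_t\one_{\G\setminus H}\,t^{-3/2}dt=1/\ell$ in $H$. We define $D$ on $\Om$ by
\[
\frac1{D(z)}=c_0\int_0^\infty P_t\one_{\G\setminus\Om}(z)\,\frac{dt}{t^{3/2}},
\]
and we set
\[
a=\big|\,|\nabla D|-1\big|+\sum_{k=2}^{s+1}\dO^{\,k-1}|\nabla^kD| .
\]

\begin{proposition}\label{dist}
The function $D$ is smooth, $D\simeq\dO$, $a\lesssim1$, and
\begin{equation}\label{acarl}
\int_{\Om\cap B(x_0,R)}\frac{a^2}{\dO}\lesssim R^{Q-1},\qquad x_0\in\partial\Om,\ R>0 .
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{gauss}, $1/D(z)=\int_{\G\setminus\Om}J(y^{-1}z)\,dy$, where $J$ is smooth and positive on $\G\setminus\{0\}$ and homogeneous of degree $-Q-1$. This gives $|\nabla^k(1/D)|\lesssim\dO^{-1-k}$, and (D.1) gives $1/D\gtrsim1/\dO$. The first three claims follow.

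Let $z\in\Om$, let $r\in2^{\mathbb Z}$ satisfy $r/2<\dO(z)\le r$, and let $x\in\partial\Om\cap B(z,2\dO(z))$. Write $\gamma_j=\gamma(x,2^jr)$. We claim that
\begin{equation}\label{apoint}
a(z)\lesssim b:=\sum_{j\ge2}2^{-j}\gamma_j .
\end{equation}
Since $a\lesssim1$, we may assume that $\gamma_2$ is small. Let $H_j=\{\ell_j>0\}$, with normal $n_j$, realize $\gamma_j$. The reverse form of \eqref{half} gives
\[
|n_j-n_{j+1}|+\frac{|\ell_j(x)-\ell_{j+1}(x)|}{2^jr}\lesssim\gamma_j+\gamma_{j+1}
\]
when $|\ell_{j+1}(x)|\le2^{j-1}r$. The same inequality holds when $2^{j-1}r<|\ell_{j+1}(x)|\le 2^jr$. Indeed, the Euclidean comparison only needs one of the two hyperplanes to meet the ball of half radius, provided the distance from the center to the other is at most the radius. Summing and using \eqref{half}, we get
\[
|(\Om\triangle H_2)\cap B(x,2^jr)|\lesssim(2^jr)^Q(\gamma_2+\dots+\gamma_j).
\]
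We have $\ell_2(z)\le4r$. We also have $\ell_2(z)\ge\dO(z)/2$, since otherwise $B(z,\dO(z))\setminus H_2$ would contain a ball of radius $\dO(z)/4$ and $\gamma_2$ would not be small. So $\Om\triangle H_2$ does not meet $B(z,\dO(z)/2)$, and for $0\le k\le s+1$,
\[
\left|\nabla^k\Big(\frac1D-\frac1{\ell_2}\Big)(z)\right|\lesssim\int_{\Om\triangle H_2}\frac{dy}{d(y,z)^{Q+1+k}}\lesssim r^{-1-k}\,b .
\]
Multiplying by $D\ell_2$ and using the Leibniz rule, we find $|\nabla^k(D-\ell_2)(z)|\lesssim r^{1-k}b$. As $\nabla\ell_2$ is a constant unit vector, this proves \eqref{apoint}.

Now square \eqref{apoint}, average in $x$ with respect to $\sigma$, and integrate in $z$. By (D.2) and Fubini's theorem,
\[
\int_{\Om\cap B(x_0,R)}\frac{a^2}{\dO}\lesssim\sum_{j\ge2}2^{-j}\sum_{r\in2^{\mathbb Z},\,r\le2R}\int_{B(x_0,3R)}\gamma(x,2^jr)^2d\sigma(x).
\]
For each $j$, the terms with $2^jr\le3R$ are controlled by \eqref{F}. There are at most $j$ other terms, and each is $O(R^{Q-1})$ because $\gamma$ is bounded. This proves \eqref{acarl}.
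\end{proof}

\subsection{A Carleson estimate for bounded harmonic functions}

We shall use the interior estimate
\begin{equation}\label{int}
|\nabla^ku(z)|^2\lesssim \rho^{2-2k-Q}\int_{B(z,\rho)}|\nabla u|^2,\qquad 1\le k\le s,
\end{equation}
valid for $u$ harmonic in $B(z,\rho)$. It follows from hypoellipticity, the Poincar\'e inequality and scaling. In the same way, $|\nabla^ku(z)|\lesssim\rho^{-k}\sup|u|$.

\begin{proposition}\label{CME}
If $u$ is harmonic in $\Om$ and $|u|\le1$, then for $x_0\in\partial\Om$ and $R>0$,
\[
\int_{\Om\cap B(x_0,R)}\dO\,|\nabla u|^2\lesssim R^{Q-1}.
\]
\end{proposition}

\begin{proof}
\textbf{Step 1.} We first list the admissible errors. For small $\varepsilon>0$, let
\[
\chi(z)=\chi_1(\delta_{1/R}(x_0^{-1}z))\,\chi_2(D(z)/\varepsilon).
\]
Here $\chi_1\in C_0^\infty(B(2))$ equals $1$ on $B(1)$, the smooth function $\chi_2$ equals $0$ on $[0,1]$ and $1$ on $[2,\infty)$, and both take values in $[0,1]$. With $C$ large, put
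\[
\tau=\big(\dO/R+\one_{\{\varepsilon/C\le\dO\le C\varepsilon\}}\big)\one_{B(x_0,3R)},\qquad e=\sum_{k=1}^s\dO^{\,k}|\nabla^ku|,\qquad I=\int\chi D|\nabla u|^2 .
\]
Then $I<\infty$, $e\lesssim1$, and $\dO^{\,k}|\nabla^k\chi|\lesssim\tau$ for $1\le k\le s+1$. By (D.2), $\int_\Om\tau/\dO\lesssim R^{Q-1}$. Moreover $\chi(z)\le\chi(z')+C'\tau(z)$ for $z'\in B(z,\dO(z)/2)$. So \eqref{int} and Fubini's theorem give $\int\chi e^2/\dO\lesssim I+R^{Q-1}$.

Let us write $A\equiv B$ when $|A-B|\lesssim R^{Q-1}+(R^{Q-1}I)^{1/2}$. By \eqref{acarl} and the Cauchy--Schwarz inequality,
\begin{equation}\label{negl}
\int_\Om\frac{\chi\,a\,(a+e)+\tau}{\dO}\equiv0 .
\end{equation}
Every error below is bounded by a multiple of this integral. Since $L(u^2)=2|\nabla u|^2$,
\begin{equation}\label{start}
2I=\int u^2L(\chi D)\equiv\int\chi\,u^2LD .
\end{equation}

\textbf{Step 2.} Let $N=\nabla D$ and $N_i=X_iD$. Let $b$ be the product of $u^2$ with a polynomial in $N$. We claim that
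\begin{equation}\label{vert}
\int\chi\,D^{j-1}\,b\,ZN_i\equiv0\qquad\text{for } Z\in V_j,\ j\ge2 ,
\end{equation}
with constants depending also on $Z$ and on the polynomial. We argue by descending induction on $j$, starting from $V_{s+1}=\{0\}$. Let $2\le j\le s$. The field $Z$ is a derivation, and it is also a combination of products of $j$ horizontal fields. Therefore
\[
D^{j-1}|ZD|+D^j|ZN|+D|\nabla N|\lesssim a,\qquad D^j|Z(N_kb)|+D|\nabla(N_kb)|\lesssim a+e .
\]
The bound on $ZD$ is where $j\ge2$ is used. Since $\big||N|^2-1\big|\lesssim a$, we may insert a factor $|N|^2$ and then integrate by parts:
\[
\int\chi D^{j-1}b\,ZN_i\equiv\frac1j\sum_k\int\chi\,X_k(D^j)\,N_kb\,ZN_i\equiv-\frac1j\sum_k\int\chi D^jN_kb\,X_kZN_i .
\]
Write $X_kZ=[X_k,Z]+ZX_k$. The first part contributes an admissible error by the induction hypothesis. For the second,
\[
\int\chi D^jN_kb\,ZX_kN_i=-\int Z(\chi D^jN_kb)\,X_kN_i\equiv0,
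\]
because $|Z(\chi D^jN_kb)|\lesssim\chi(a+e)+\tau$. This proves \eqref{vert}.

\textbf{Step 3.} We apply \eqref{vert} with $Z=[X_k,X_i]$ and $b=u^2N_i$, and integrate the outer derivative by parts. Up to \eqref{negl}, only the terms in which it falls on $D$ remain:
\begin{align*}
0&\equiv\sum_{i,k}\int\chi D\,u^2N_i\,(X_kX_i-X_iX_k)N_k\\
&\equiv\int\chi\,u^2\Big(|N|^2LD-\frac12\,N\cdot\nabla|N|^2\Big).
\end{align*}
In the first term we may replace $|N|^2$ by $1$, since $|LD|\lesssim a/\dO$. For the second term,
\[
\int\chi\,u^2N\cdot\nabla|N|^2=-\int(|N|^2-1)\sum_iX_i(\chi u^2N_i)\equiv0 .
\]
Hence $\int\chi u^2LD\equiv0$. By \eqref{start}, $I\lesssim R^{Q-1}+(R^{Q-1}I)^{1/2}$, and so $I\lesssim R^{Q-1}$. It remains to let $\varepsilon\to0$.
\end{proof}

\subsection{The $A_\infty$ property}

We now assume (D.3) as well. Let $A(x,r)$ be the center of a ball of radius $r/M$ contained in $\Om\cap B(x,r)$. The next statement collects the standard consequences of boundary H\"older continuity, of the comparison between harmonic measure and the Green function, and of the boundary Harnack principle. See \cite{CG1}, and \cite{KM} for a framework that includes unbounded domains.

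\begin{theorem}\label{NTA}
In a chord-arc domain each $\omega^z$ is a probability measure. There are $C_0,\vartheta>0$, depending only on $\G$ and $M$, such that for $x\in\partial\Om$, $0<r<\diam\Om$ and $z\in\Om$:
\begin{itemize}
\item[(i)] $\omega^z(\partial\Om\setminus B(x,r))\le C_0\,(d(z,x)/r)^\vartheta$.
\item[(ii)] If $d(z,x)\ge C_0r$, then $\omega^z(B(x,2r))\le C_0\,\omega^z(B(x,r))$, and
\[
\omega^z(E)\le C_0\,\omega^{A(x,r)}(E)\,\omega^z(B(x,r))\quad\text{for every Borel set } E\subset B(x,r).
\]
\end{itemize}
\end{theorem}

The passage from Proposition \ref{CME} to $A_\infty$ follows Kenig, Kirchheim, Pipher and Toro \cite{KKPT}, with the random signs of \cite{GMT}.

\begin{proof}[Proof of Theorem \ref{thmA}]
Take a system of dyadic cubes on $\partial\Om$, see \cite{HK}. A cube $K$ satisfies $\partial\Om\cap B(x_K,cr_K)\subset K\subset B(x_K,r_K)$. Fix a cube $K_0$ and a pole $z$ with $d(z,x_{K_0})\ge Cr_{K_0}$, where $C$ is large. Then $\omega=\omega^z$ is doubling on the subcubes of $K_0$. We shall find $\eta\in(0,1)$ such that, for all integers $k\ge1$ and Borel sets $E\subset K_0$,
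\begin{equation}\label{goal}
\omega(E)<\eta^{k+1}\omega(K_0)\quad\Longrightarrow\quad\sigma(E)\lesssim\sigma(K_0)/k .
\end{equation}

By outer regularity we may assume that $E$ is relatively open in $K_0$. For $1\le j\le k+1$, let $\mathcal F_j$ be the family of maximal subcubes $K$ of $K_0$ with $\omega(E\cap K)>\eta^{k+2-j}\omega(K)$, and let $O_j$ be their union. Then $K_0\notin\mathcal F_j$ and $E\subset O_{k+1}\subset\dots\subset O_1$. If $K\in\mathcal F_j$ and $j\le k$, maximality and doubling give
\[
\omega(O_{j+1}\cap K)\le\eta^{-(k+1-j)}\omega(E\cap K)\le C\eta\,\omega(K)\le\omega(K)/2
\]
for $\eta$ small. The sets $E_K=K\setminus O_{j+1}$ are pairwise disjoint. Let $u_K(y)=\omega^y(E_K)$.

By Theorem \ref{NTA}(ii), $u_K(A(x_K,r_K))\ge c_1>0$. By (D.2) there is $x'\in\partial\Om$ with $2r_K\le d(x',x_K)\lesssim r_K$. By Theorem \ref{NTA}(i), $u_K(A(x',c_2r_K))\le c_1/2$ if $c_2$ is small. By (D.3), these two points are joined by a curve of length $\lesssim r_K$ on which $\dO\gtrsim r_K$. At some point of this curve $|\nabla u_K|\gtrsim1/r_K$. Hence \eqref{int} gives
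\[
\int_{\Om\cap B_0}\dO|\nabla u_K|^2\gtrsim r_K^{Q-1}\gtrsim\sigma(K),\qquad B_0=B(x_{K_0},C'r_{K_0}).
\]
Any finite sum $\sum\pm u_K$ is bounded by $1$. Applying Proposition \ref{CME} and averaging over the signs, we obtain
\[
k\,\sigma(E)\le\sum_{j=1}^k\sum_{K\in\mathcal F_j}\sigma(K)\lesssim\sum_{j=1}^k\sum_{K\in\mathcal F_j}\int_{\Om\cap B_0}\dO|\nabla u_K|^2\lesssim\sigma(K_0).
\]
This is \eqref{goal}.

The implication \eqref{goal} holds, with the same pole, on every subcube of $K_0$. For two doubling measures this is the Coifman--Fefferman condition, which implies two-sided power estimates on cubes; see \cite{CF}, and \cite[Appendix B]{HM} for the dyadic form. Finally, a boundary ball is covered by a bounded number of cubes whose size, $\sigma$-measure and $\omega$-measure are comparable to its own. So the estimates pass to balls.
\end{proof}

\subsection{Domains of class $C^{1,1}$}\label{sec:smooth}

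\begin{proof}[Proof of Proposition \ref{smooth}]
Such a domain is NTA by \cite{MM}, and its perimeter is Ahlfors regular by \cite{CG2}. It remains to check \eqref{F}, and it is enough to do so for small $R$.

Write $\Om=\{\varrho>0\}$ with a $C^{1,1}$ defining function. For $x\in\partial\Om$ and $z\in B(r)$ we have $\varrho(xz)=\nabla\varrho(x)\cdot\bar z+O(r^2)$. Hence $\gamma(x,r)\lesssim\min(1,r/|\nabla\varrho(x)|)$ and
\[
\sum_{r\in2^{\mathbb Z},\,r\le R}\gamma(x,r)^2\lesssim1+\log_+\frac R{|\nabla\varrho(x)|}.
\]
If $|\nabla\varrho|\ge R$ on $\partial\Om\cap B(x_0,R)$, we are done. Otherwise choose $x'$ in this set with $|\nabla\varrho(x')|<R$, and put $\tilde\varrho(z)=R^{-2}\varrho(x'\delta_Rz)$. On a fixed coordinate box containing $B(2)$, the Euclidean gradient of $\tilde\varrho$ is bounded, and its derivative in some direction of $V_2$ is bounded below. So $\{\tilde\varrho=0\}\cap B(2)$ has bounded Euclidean area. The rescaled perimeter has density $\lesssim q$ with respect to this area, where $q=|\nabla\tilde\varrho|=|\nabla\varrho|/R$. Since $q\log_+(1/q)\le1$, \eqref{F} follows.
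\end{proof}

\section{The hypergenerated case}

In this section $\Om$ satisfies (D.1) and (D.2), and the constants depend only on $\G$ and $M$. We measure the oscillation of the normal in a weak norm:
\[
\alpha(x,r)=\min_{n\in\R^m}\ \sup_\psi\ r^{1-Q}\left|\int\psi\,(\nu-n)\,d\sigma\right|,
\]
where $\psi$ runs over the $\frac1r$-Lipschitz functions that vanish outside $B(x,r)$.

\subsection{Pseudo-Poincar\'e inequality and oscillation of the normal}

For such a function $\psi$ and $0<t\le r^2$, we have the localized pseudo-Poincar\'e inequality
\begin{equation}\label{pseudo}
|\psi-P_t\psi|(y)\lesssim\frac{\sqrt t}{r}\,e^{-c\,d(x,y)^2/r^2}.
\end{equation}
To see it, integrate $|\psi(y)-\psi(y')|\le d(y,y')/r$ against the heat kernel and use \eqref{gauss}. When $d(x,y)\ge2r$, only the points with $d(y,y')\ge d(x,y)/2$ contribute.

\begin{proposition}\label{normal}
In any Carnot group, for $x_0\in\partial\Om$ and $R>0$,
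\[
\sum_{r\in2^{\mathbb Z},\,r\le R}\int_{B(x_0,R)}\alpha(x,r)^2d\sigma(x)\lesssim R^{Q-1}.
\]
\end{proposition}

\begin{proof}
Let $\sigma_0$ be the restriction of $\sigma$ to $B(x_0,2R)$. Put
\[
\mu_t=P_t\sigma_0,\qquad\nu_t=\frac{P_t(\nu\sigma_0)}{\mu_t},\qquad\Phi(t)=\int_\G|\nu_t|^2\mu_t .
\]
Then $0\le\Phi\le\sigma_0(\G)\lesssim R^{Q-1}$, and $\mu_t\lesssim t^{-1/2}$ by (D.2) and \eqref{gauss}. For $t<T$, expanding the square gives
\[
V_{t,T}(z):=P_{T-t}\big(|\nu_t-\nu_T(z)|^2\mu_t\big)(z)=P_{T-t}(|\nu_t|^2\mu_t)(z)-|\nu_T(z)|^2\mu_T(z).
\]
Therefore $\int_\G V_{t,T}=\Phi(t)-\Phi(T)$. In particular $\Phi$ is nonincreasing.

Let $x\in\partial\Om\cap B(x_0,R)$ and $r\le R$, and let $\psi$ be a test function for $\alpha(x,r)$. Put $t_j=4^{-j}r^2$, $\psi_0=\psi$, and $\psi_j=\psi-P_{3t_j}\psi$ for $j\ge1$. Then $\psi=\sum_{j\ge0}P_{t_j}\psi_j$ uniformly. By the symmetry of $P_t$,
\[
\int\psi\,(\nu-n)\,d\sigma=\sum_{j\ge0}\int_\G\psi_j\,(\nu_{t_j}-n)\,\mu_{t_j}.
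\]
Let $T=4^{j_0}r^2$, where the integer $j_0$ is large and depends only on $\G$. By \eqref{pseudo} and the lower bound in \eqref{gauss},
\[
|\psi_j(y)|\lesssim2^{-j}r^Q\,p_{T-t_j}(y^{-1}z),\qquad y\in\G,\ z\in B(x,r).
\]
We choose $n=\nu_T(z)$ and apply the Cauchy--Schwarz inequality:
\[
\alpha(x,r)\lesssim r\sum_{j\ge0}2^{-j}\big(V_{t_j,T}(z)\,\mu_T(z)\big)^{1/2},\qquad\text{so}\qquad\alpha(x,r)^2\lesssim r\sum_{j\ge0}2^{-j}V_{t_j,T}(z).
\]
Averaging over $z\in B(x,r)$ and integrating in $x$, we obtain
\[
\int_{B(x_0,R)}\alpha(x,r)^2d\sigma(x)\lesssim\sum_{j\ge0}2^{-j}\big(\Phi(4^{-j}r^2)-\Phi(4^{j_0}r^2)\big).
\]
For fixed $j$, the sum of these differences over $r\in2^{\mathbb Z}$ telescopes and is at most $(j+j_0)\,\sigma_0(\G)$.
\end{proof}

\subsection{From the normal to flatness}

From now on $\G$ is hypergenerated. Let $X\in V_1$ be a unit vector, and let $\mathfrak w$ be the Lie algebra generated by $X^\perp\subset V_1$. Since $[X,X^\perp]\subset V_2\subset\mathfrak w$, the derivation $\operatorname{ad}X$ preserves $\mathfrak w$. So $\mathfrak w$ is an ideal of codimension one, and
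\begin{equation}\label{w}
\mathfrak w=X^\perp\oplus V_2\oplus\dots\oplus V_s .
\end{equation}

\begin{lemma}\label{improve}
There are $\Lambda\in2^{\mathbb N}$ and $C$ with the following property. For every $\rho\in(0,1/2]$ there is $C_\rho$ such that, for $x\in\partial\Om$ and $0<r<\diam\Om$,
\[
\gamma(x,r)\le C_\rho\,\alpha(x,\Lambda r)+C\rho\,r^{1-Q}\int_{B(x,2r)}\gamma(y,\rho r)\,d\sigma(y).
\]
\end{lemma}

\begin{proof}
We normalize $x=0$ and $r=1$, and put $\alpha=\alpha(0,\Lambda)$. Write a minimizing vector as $n=|n|X$ with $|X|=1$. Let $\lambda(z)=X\cdot\bar z$ and $W=\{\lambda=0\}=\exp\mathfrak w$. Since $\gamma$ is bounded, we may assume that $\alpha$ is small in terms of $\rho$.

\textbf{Step 1.} We show that $\Om$ is almost invariant under $W$ in a weak sense. For $\psi\in C_0^\infty(B(\Lambda))$ and a unit vector $Y\in X^\perp$, the definition of $\alpha$ gives
\begin{equation}\label{weak}
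\left|\int_\Om Y\psi\right|\le C\alpha\|\nabla\psi\|_\infty,\qquad\text{and}\qquad\int_\Om X\psi\le C\alpha\|\nabla\psi\|_\infty\quad\text{if }\psi\ge0 .
\end{equation}
By \eqref{w}, each $Z\in\mathfrak w$ is a combination of products of at most $s$ fields of $X^\perp$. Hence $|\int_\Om Z\psi|\le C\alpha|Z|\,\|\psi\|_{C^s}$. The constant is uniform in $X$, by compactness of the sphere.

Let $\hat Z$ be the right-invariant field that agrees with $Z$ at $0$. Since $\mathfrak w$ is an ideal, $\hat Z=\sum c_iZ_i$, where $(Z_i)$ is a basis of $\mathfrak w$ and the $c_i$ are polynomials. Since $\hat Z$ is divergence free, $\hat Z\psi=\sum Z_i(c_i\psi)$. So the same bound holds for $\hat Z$. We fix $\Lambda$ large and integrate along the flow of $\hat Z$, which gives
\begin{equation}\label{transl}
\left|\int_\Om\big(\psi(w^{-1}z)-\psi(z)\big)dz\right|\le C\alpha\|\psi\|_{C^s},\qquad w\in W\cap B(10),\ \psi\in C_0^\infty(B(5)).
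\end{equation}

\textbf{Step 2.} Let $\eta>0$ be a small constant depending only on $\G$. If $\alpha$ is small enough, then
\begin{equation}\label{slab}
B(3)\cap\{\lambda\ge\eta\rho\}\subset\Om,\qquad B(3)\cap\{\lambda\le-\eta\rho\}\subset\G\setminus\overline\Om .
\end{equation}
Otherwise, take a sequence of counterexamples with the same constant $M$ and with $\alpha\to0$. Their perimeters are locally uniformly bounded. By the compactness theorem of \cite{GN}, we may assume that the sets converge in $L^1_{loc}$ and that the vectors $X$ converge. By \eqref{transl} and \eqref{weak}, the indicator of the limit is a nondecreasing function of $\lambda$ in $B(5)$. Condition (D.1) at the origin forces the limit to be $\{\lambda>0\}$ there. But if a point $z$ violates \eqref{slab}, then (D.1) shows that $\Om\triangle\{\lambda>0\}$ fills a fixed proportion of $B(z,\eta\rho)$. This contradicts the convergence.

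\textbf{Step 3.} We find one half-space that approximates $\Om$ in all balls of radius $\rho$. Fix $\theta\in C_0^\infty(B(1/2))$ with $\theta\ge0$ and $\theta=1$ on $B(1/4)$. For $w\in W$ let
\[
\theta_w(z)=\rho^{-Q}\theta(\delta_{1/\rho}(w^{-1}z)),\qquad G(c)=\int_{\{\lambda>c\}}\theta_w .
\]
The function $G$ does not depend on $w$, and $-G'\gtrsim1/\rho$ on $[-\rho/8,\rho/8]$. By \eqref{slab}, there is $c_*\in[-\eta\rho,\eta\rho]$ with $G(c_*)=\int_\Om\theta_0$. Let $H_*=\{\lambda>c_*\}$. We claim that, for $y\in\partial\Om\cap B(2)$,
\begin{equation}\label{one}
\rho^{-Q}|(\Om\triangle H_*)\cap B(y,\rho)|\lesssim\epsilon_y:=\gamma(y,\rho)+C_\rho\alpha ,
\end{equation}
where the implicit constant does not depend on $\rho$.

Let $H_y=\{\ell_y>0\}$, with normal $n_y$, realize $\gamma(y,\rho)$. Let $w=y\exp(-\lambda(y)X)$, so that $w\in W$ and $d(w,y)\le\eta\rho$. By \eqref{slab}, both $\Om$ and $H_y$ differ from $\{\lambda>0\}$ in $B(y,\rho)$ by a set of measure $O(\eta\rho^Q)$. For $\eta$ small, the reverse form of \eqref{half} then gives $n_y\cdot X>0$ and $|\ell_y(w)|\le\rho/8$.

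For a unit vector $Y\in X^\perp$ we have
\[
\int_{H_y}Y\theta_w=-(Y\cdot n_y)\int\theta_w\,d|\nabla\one_{H_y}| .
\]
The last integral is $\gtrsim1/\rho$. The left side is $O(\epsilon_y/\rho)$, by \eqref{weak} and the choice of $H_y$. Hence $|n_y-X|\lesssim\epsilon_y$. With $c_y=-\ell_y(w)$, \eqref{half} now gives
\[
\rho^{-Q}|(\Om\triangle\{\lambda>c_y\})\cap B(y,\rho)|\lesssim\epsilon_y .
\]
In particular $|G(c_y)-\int_\Om\theta_w|\lesssim\epsilon_y$. By \eqref{transl}, $|\int_\Om\theta_w-G(c_*)|\le C_\rho\alpha$. Therefore $|c_y-c_*|\lesssim\rho\,\epsilon_y$, and \eqref{one} follows.

\textbf{Step 4.} Let $z\in(\Om\triangle H_*)\cap B(1)$. By \eqref{slab}, $|\lambda(z)|\le\eta\rho$, and the line $z\exp(\R X)$ meets $\partial\Om$ within distance $2\eta\rho$ of $z$. Thus $\sigma(B(z,\rho))\gtrsim\rho^{Q-1}$. By Fubini's theorem and \eqref{one},
\[
\gamma(0,1)\le|(\Om\triangle H_*)\cap B(1)|\lesssim\rho^{1-Q}\int_{B(2)}|(\Om\triangle H_*)\cap B(y,\rho)|\,d\sigma(y)\lesssim\rho\int_{B(2)}\epsilon_y\,d\sigma(y).\qedhere
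\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Put $g(r,R)=\int_{B(x_0,R)}\gamma(x,r)^2d\sigma$ and $f(r,R)=\int_{B(x_0,R)}\alpha(x,r)^2d\sigma$. For $r<\diam\Om$, Lemma \ref{improve}, the Cauchy--Schwarz inequality and (D.2) give
\[
g(r,R)\le C'_\rho\,f(\Lambda r,R)+C'\rho^2\,g(\rho r,R+2r).
\]
Fix a dyadic $\rho\le1/2$ with $C'\rho^2\le1/2$. Since $\gamma$ is bounded, iteration yields, for $r\le R$,
\[
g(r,R)\lesssim\sum_{i\ge0}2^{-i}f(\Lambda\rho^ir,5R).
\]
We sum over dyadic $r$ and apply Proposition \ref{normal}. If $R\ge\diam\Om$, the remaining scales $\diam\Om\le r\le R$ contribute at most $C\sigma(\G)(1+\log(R/\diam\Om))\lesssim R^{Q-1}$.
\end{proof}

\section{The non hypergenerated case}

The construction takes place in $\Hei^1$, which we identify with $\R^3$ by
\[
(x,y,t)(x',y',t')=(x+x',y+y',t+t'+xy'),\qquad X=\partial_x,\quad Y=\partial_y+x\partial_t .
\]
We write $w=(y,t)$, and we regard functions on $\T^2=\R^2/\mathbb Z^2$ as periodic functions of $w$. Translations in $w$ are left translations, so they commute with $L$. Volume integrals of periodic functions are taken over one period.

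\subsection{Periodic graphs}

For $\varphi\in C(\T^2)$ let $\Om_\varphi=\{x>\varphi(w)\}$. If $\varphi$ is smooth, its intrinsic slope is
\[
S_\varphi=\partial_y\varphi+\varphi\,\partial_t\varphi ,
\]
and $\nabla(x-\varphi)=(1,-S_\varphi)$ on the boundary. Let
\[
\mathcal S=\{\varphi\in C^\infty(\T^2):\ \|\varphi\|_\infty<1,\ \|S_\varphi\|_\infty<1\},
\]
and let $\mathcal X$ be the closure of $\mathcal S$ in $C(\T^2)$. We denote by $\omega_\varphi$ the image of the measure $\int_{[0,1]^2}\omega^{(2,w)}dw$ under the projection $\partial\Om_\varphi\to\T^2$. It is a probability measure.

\begin{lemma}\label{graphs}
The sets $\Om_\varphi$, $\varphi\in\mathcal X$, are intrinsic Lipschitz domains with a common constant $\kappa$, and $\sigma\le\sqrt2\,dw$ on their boundaries. The map $\varphi\mapsto\omega_\varphi$ is weakly continuous on $\mathcal X$.
\end{lemma}

\begin{proof}
The first claim is known, and we recall the argument. Let $\varphi\in\mathcal S$. A left translation of its graph is the graph of a smooth bounded function with slope at most $1$, so we may assume $\varphi(0)=0$. The solutions of $\tau'(y)=\varphi(y,\tau(y))$ are global and satisfy $|\tau''|\le1$. Let $\tau_0$ pass through the origin and $\tau_1$ through $(y,t)$. Their difference does not change sign, and its second derivative is bounded by $2$. Hence $|\tau_1'-\tau_0'|^2\le4|\tau_1-\tau_0|$, which gives
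\[
|\varphi(y,t)|\le|y|+2\,(|t|+y^2/2)^{1/2}.
\]
This implies the condition in the definition, and it passes to uniform limits. So do the inequalities $X\one_{\Om_\varphi}\pm Y\one_{\Om_\varphi}\ge0$. Since $X\one_{\Om_\varphi}$ is the measure $dw$ carried by the graph, we get $\sigma\le\sqrt2\,dw$.

Let $g\in C^\infty(\T^2)$, and let $u_\varphi(z)=\int g\,d\omega^z$ in $\Om_\varphi$. By Theorem \ref{NTA}(i), $u_\varphi-g$ tends to $0$ at the boundary, uniformly in $\varphi\in\mathcal X$. By the maximum principle for bounded harmonic functions in $\Om_\varphi\cap\Om_{\varphi'}$, the difference $u_\varphi-u_{\varphi'}$ tends uniformly to $0$ as $\|\varphi-\varphi'\|_\infty\to0$. This proves the continuity.
\end{proof}

For $\varphi\in\mathcal S$ let $h_\varphi(z)=x(z)-\int x\,d\omega^z$. This function is periodic, harmonic and positive in $\Om_\varphi$, and it vanishes on the boundary. The boundary is not characteristic, so $h_\varphi$ is smooth up to it \cite{KN,Jer}. Let $q_\varphi$ be the boundary value of $Xh_\varphi$. Comparison with $e^{A(x-\varphi)}-1$, which is subharmonic in $\{0<x-\varphi<1\}$ for large $A$, shows that $q_\varphi>0$.

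\begin{lemma}\label{kernel}
For $\varphi\in\mathcal S$ we have $\omega_\varphi=k_\varphi\,dw$, where
\[
k_\varphi=(Xh_\varphi-S_\varphi Yh_\varphi)\big|_{x=\varphi}=q_\varphi\,(1+S_\varphi^2).
\]
\end{lemma}

\begin{proof}
Let $u$ be the bounded harmonic extension of $g\in C^\infty(\T^2)$. Write $h_\varphi=x-v$, where $v$ is bounded and harmonic. For $R\ge2$, Green's formula in $\{\varphi<x<R\}$ gives
\[
\int g\,k_\varphi\,dw=\int_{\{x=R\}}(u-R\,\partial_xu)\,dw+\int_{\{x=R\}}(v\,\partial_xu-u\,\partial_xv)\,dw .
\]
For $x\ge2$ the mean $\int u\,dw$ is affine and bounded, hence constant. So the first term equals $\int g\,d\omega_\varphi$. The function $\int u^2dw$ is bounded and has second derivative $2\int|\nabla u|^2dw$. Thus $\nabla u$ is square integrable on $\{x>2\}$, and so is $\nabla v$. The second term therefore tends to $0$ along a sequence $R\to\infty$.
\end{proof}

We detect singularity through the Hellinger affinity
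\[
\mathcal A(\varphi)=\inf\left\{\frac12\int g\,d\omega_\varphi+\frac12\int\frac{dw}g\ :\ g\in C(\T^2),\ g>0\right\}.
\]
It is upper semicontinuous on $\mathcal X$. If $k$ is the density of the absolutely continuous part of $\omega_\varphi$, then $\mathcal A(\varphi)\ge\int\sqrt k\,dw$. So $\mathcal A(\varphi)=0$ implies $\omega_\varphi\perp dw$. For $\varphi\in\mathcal S$ we have $\mathcal A(\varphi)=\int\sqrt{k_\varphi}\,dw\le1$.

\subsection{The effect of one corrugation}

\begin{proposition}\label{corr}
There are absolute constants $\beta_0,c_3\in(0,1/2)$ with the following property. Let $\varphi\in\mathcal S$ and $0<\beta\le\beta_0$, and let $U\subset\T^2$ be a nonempty open set on which $|S_\varphi|<1-3\beta^2$. Then there are functions $\varphi_r\in\mathcal S$, defined for small $r>0$, such that:
\begin{itemize}
\item[(i)] $\varphi_r\to\varphi$ uniformly and $S_{\varphi_r}\to S_\varphi$ weakly in $L^2$, as $r\to0$;
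\item[(ii)] $|S_{\varphi_r}-S_\varphi|\le3\beta^2$;
\item[(iii)] $\mathcal A(\varphi_r)\le\mathcal A(\varphi)-c_3\beta^2\int_U\sqrt{k_\varphi}\,dw$.
\end{itemize}
\end{proposition}

\begin{proof}
We write $S,h,q,k$ for the objects attached to $\varphi$, and $S_r,h_r,k_r,\Om_r$ for those attached to $\varphi_r$. The symbols $O$ and $o$ refer to $r\to0$ with all other data fixed. The constants $c_i$ and $C$ are absolute.

\textbf{Step 1.} We define the perturbation. Take finitely many disjoint small open squares in $U$, and a smooth function $0\le\chi\le1$ with compact support in their union, such that
\[
\int\chi^2\sqrt k\ge\frac12\int_U\sqrt k .
\]
If the squares are small enough, each carries a smooth solution $\zeta$ of $\partial_y\zeta+\varphi\,\partial_t\zeta=0$ with $p:=\partial_t\zeta\in[\frac12,\frac32]$. Set
\[
b_r=\chi\,\sin\frac{\beta y}r\,\cos\frac\zeta{r^2},\qquad\psi=\beta r\,b_r,\qquad\varphi_r=\varphi+\psi .
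\]
Since $(y,\zeta)$ are coordinates on each square, $b_r\to0$ and $b_r^2\to\chi^2/4$ weakly. We have
\[
S_r-S=(\partial_y+\varphi\,\partial_t)\psi+\psi\,\partial_t\psi+\psi\,\partial_t\varphi=\partial_y\psi+\partial_t(\varphi\psi+\psi^2/2).
\]
The first expression gives
\begin{equation}\label{slope}
|S_r-S|\le2\beta^2\chi+O(r),
\end{equation}
and the second tends to $0$ in the sense of distributions. As $\varphi_r=\varphi$ off the support of $\chi$, we obtain $\varphi_r\in\mathcal S$, (i) and (ii).

\textbf{Step 2.} We prove an energy identity. Extend $h$ smoothly and periodically across the boundary, and let $v=h-h_r$ in $\Om_r$. The function $v$ is bounded, and on $\partial\Om_r$,
\begin{equation}\label{bdry}
v=q\psi+O(r^2),\qquad Xv-S_rYv=k+qS(S_r-S)-k_r+O(r).
\end{equation}
Moreover $Lv=Lh$ vanishes outside $\{\varphi_r<x<\varphi\}$, where it is $O(r)$. Compare $\pm v$ with a large multiple of $r$ times a bounded concave function of $x$, positive for $x\ge-1$, whose second derivative is $-1$ on $[-1,1]$. The maximum principle gives $v=O(r)$ throughout $\Om_r$.

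Let $f=1/(q\sqrt k)$ and $F(x,w)=f(w)f_0(x)$, where $f_0\in C_0^\infty(\R)$ is nonnegative and equals $1$ on $[-2,2]$. Integrating by parts,
\[
\int_{\Om_r}F|\nabla v|^2=-\int_{\T^2}f\,v\,(Xv-S_rYv)\big|_{x=\varphi_r}\,dw+O(r^2).
\]
The remainder collects the integrals of $FvLv$ and $v^2LF$ and a boundary integral containing $v^2$. We insert \eqref{bdry} and use $\int k_r=1$, the weak convergence $b_r\to0$, and \eqref{slope}. With $E=\int fq^2\chi^2\,dw$, this gives
\begin{equation}\label{upper}
\int_{\Om_r}F|\nabla v|^2\le\beta r\int\frac{b_r\,k_r}{\sqrt k}\,dw+2\beta^3rE+o(r).
\end{equation}

\textbf{Step 3.} We bound the energy from below. Above one of the squares, use the coordinates $(\xi,y,\zeta)$, where $\xi=Y\zeta=p\,(x-\varphi)$. Their Jacobian is $p^2$, and
\[
X=p\,\partial_\xi,\qquad Y=\tilde Y+(-pS+O(|\xi|))\,\partial_\xi,\qquad\tilde Y:=\partial_y+\xi\,\partial_\zeta .
\]
Hence $|\partial_\xi v|+|\tilde Yv|\le C|\nabla v|$ for $|\xi|\le6r$ and $r$ small. The boundary of $\Om_r$ lies in $\{|\xi|<r\}$.

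Let $(y,\zeta)\in\operatorname{supp}\chi$ and $l\in[r,2r]$. Starting from the point of $\partial\Om_r$ above $(y,\zeta)$, we perform five moves. We go up to $\xi=l+\pi r$, follow $\tilde Y$ for a time $r$, go down to $\xi=l$, follow $-\tilde Y$ for a time $r$, and go down to the boundary. This path stays in $\overline{\Om_r}$ and ends above $(y,\zeta+\pi r^2)$, where the cosine has the opposite sign. By \eqref{bdry}, the values of $v$ at the two ends differ by $2q\psi+O(r^2)$. The Cauchy--Schwarz inequality gives
\[
|2q\psi+O(r^2)|^2\le Cr\int_{\text{path}}|\nabla v|^2 .
\]
Multiply by $f$, which changes by a factor $1+o(1)$ along the path, integrate in $(y,\zeta)$, and average over $l$. At fixed $\xi$, the flow of $\tilde Y$ preserves $dy\,d\zeta$. So each of the five moves contributes at most $Cr\int F|\nabla v|^2$, the integral being taken over the part of $\Om_r$ above the square. Summing over the squares and using $b_r^2\to\chi^2/4$, we get
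\[
\int_{\Om_r}F|\nabla v|^2\ge c_4\beta^2rE-o(r).
\]
Note that $fq^2=\sqrt k/(1+S^2)\ge\sqrt k/2$. Comparing with \eqref{upper} and taking $\beta_0\le c_4/4$, we find $c_5\in(0,1)$ such that
\begin{equation}\label{correl}
\liminf_{r\to0}\int\frac{b_r\,k_r}{\sqrt k}\,dw\ge c_5\,\beta\int\chi^2\sqrt k\,dw .
\end{equation}

\textbf{Step 4.} We test $\mathcal A(\varphi_r)$ with $g=(1-\epsilon b_r)/\sqrt k$, where $\epsilon=c_5\beta/4$. We have $1/g\le\sqrt k\,(1+\epsilon b_r+2\epsilon^2\chi^2)$, and $\int k_r/\sqrt k\to\int\sqrt k$ by Lemma \ref{graphs}. So \eqref{correl} gives
\[
\limsup_{r\to0}2\mathcal A(\varphi_r)\le2\mathcal A(\varphi)-(c_5\beta\epsilon-2\epsilon^2)\int\chi^2\sqrt k\le2\mathcal A(\varphi)-\frac{c_5^2\beta^2}{16}\int_U\sqrt k .
\]
Thus (iii) holds for small $r$, with $c_3=c_5^2/64$.
\end{proof}

\subsection{Singular harmonic measure}\label{sec:sing}

Each corrugation lowers the affinity by a proportion of order $\beta^2$. The changes of slope are almost orthogonal, so each one adds only $O(\beta^4)$ to the squared $L^2$ distance between slopes. This leaves room for enough steps to make the affinity small.

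\begin{proposition}\label{generic}
For $\varphi$ in a dense $G_\delta$ subset of $\mathcal X$, all the harmonic measures of $\Om_\varphi$ are singular with respect to $\sigma$.
\end{proposition}

\begin{proof}
For $\varepsilon>0$ the set $\{\mathcal A<\varepsilon\}$ is open in $\mathcal X$. Let us show that it is dense. Take $\varphi_0\in\mathcal S$ and $\eta>0$ with $\|S_{\varphi_0}\|_\infty\le1-2\eta$. Let $\beta\le\beta_0$ satisfy $3\beta^2<\eta$ and $10\beta<\eta^2$, and put $N=\lfloor\beta^{-3}\rfloor$. We construct $\varphi_1,\dots,\varphi_N\in\mathcal S$, as close to $\varphi_0$ as we wish, such that
\begin{equation}\label{L2}
\|S_{\varphi_j}-S_{\varphi_0}\|_2^2\le10j\beta^4 .
\end{equation}
Given $\varphi_j$ with $j<N$, let $U_j=\{|S_{\varphi_j}-S_{\varphi_0}|<\eta\}$. By \eqref{L2}, its complement has measure at most $10\beta/\eta^2<1$. We apply Proposition \ref{corr} to $\varphi_j$ and $U_j$, with $r$ small, to obtain $\varphi_{j+1}$. Properties (i) and (ii) give \eqref{L2} for $j+1$. By the Cauchy--Schwarz inequality, the integral of $\sqrt{k_{\varphi_j}}$ over $\T^2\setminus U_j$ is at most $\sqrt{10\beta}/\eta$. So (iii) gives
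\[
\mathcal A(\varphi_{j+1})\le(1-c_3\beta^2)\,\mathcal A(\varphi_j)+c_3\beta^2\,\frac{\sqrt{10\beta}}\eta .
\]
It follows that $\mathcal A(\varphi_N)\le(1-c_3\beta^2)^N+\sqrt{10\beta}/\eta$, which is less than $\varepsilon$ when $\beta$ is small.

By Baire's theorem, $\{\mathcal A=0\}$ is a dense $G_\delta$. For $\varphi$ in this set, $\omega_\varphi$ is carried by a Lebesgue null subset of $\T^2$. Its lift $E$ to $\partial\Om_\varphi$ is $\sigma$-null by Lemma \ref{graphs}. We have $\omega^{(2,w)}(E)=1$ for almost every $w$. By the Harnack inequality, $\omega^z(E)=1$ for every $z\in\Om_\varphi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Suppose that $[P,P]\ne V_2$ for a hyperplane $P\subset V_1$. Let $\varpi\ne0$ be a linear form on $V_2$ that vanishes on $[P,P]$. The $2$-form $\varpi([\cdot,\cdot])$ is nonzero and vanishes on a hyperplane, so it has rank two. After rescaling $\varpi$ and changing the orthonormal basis, which does not change $L$, it equals $X_1^*\wedge X_2^*$. The rules
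\[
X_1\mapsto X,\qquad X_2\mapsto Y,\qquad Z\mapsto\varpi(Z)\,\partial_t\quad(Z\in V_2),
\]
with the other $X_i$ and the higher layers sent to $0$, define a surjective $1$-Lipschitz homomorphism $\Pi:\G\to\Hei^1$ that commutes with the dilations. Conversely, given any such homomorphism, the preimage $P\subset V_1$ of a horizontal line satisfies $[P,P]\ne V_2$. This proves the equivalence mentioned in the introduction.

Let $\varphi$ and $E$ be as in the proof of Proposition \ref{generic}. The set $\Om=\Pi^{-1}(\Om_\varphi)$ is an intrinsic Lipschitz domain in the direction $X_1$, with the same constant $\kappa$. Since $\Pi$ intertwines the two sub-Laplacians, it maps one diffusion to the other. Hence $\omega^z(\Pi^{-1}E)=1$ for every $z\in\Om$.

Fix $R>0$. For $r\le1$ and $y\in\Hei^1$, the set $\Pi^{-1}(B(y,2r))\cap B(R+1)$ has measure at most $C_Rr^4$. So $\Pi^{-1}(B(y,r))\cap B(R)$ is covered by at most $C'_Rr^{4-Q}$ balls of radius $r$. Since $\mathcal H^3(E)=0$, it follows that $\mathcal H^{Q-1}(\Pi^{-1}E)=0$. Therefore $\omega^z\perp\sigma$.
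\end{proof}

\begin{thebibliography}{99}

\bibitem{BK} F. Baudoin, B. Kim, \emph{Sobolev, Poincar\'e and isoperimetric inequalities for subelliptic diffusion operators satisfying a generalized curvature dimension inequality}, Rev. Mat. Iberoam. 30 (2014).

\bibitem{CG1} L. Capogna, N. Garofalo, \emph{Boundary behavior of nonnegative solutions of subelliptic equations in NTA domains for Carnot--Carath\'eodory metrics}, J. Fourier Anal. Appl. 4 (1998).

\bibitem{CG2} L. Capogna, N. Garofalo, \emph{Ahlfors type estimates for perimeter measures in Carnot--Carath\'eodory spaces}, J. Geom. Anal. 16 (2006).

\bibitem{CGN1} L. Capogna, N. Garofalo, D.-M. Nhieu, \emph{Properties of harmonic measures in the Dirichlet problem for nilpotent Lie groups of Heisenberg type}, Amer. J. Math. 124 (2002).

\bibitem{CGN2} L. Capogna, N. Garofalo, D.-M. Nhieu, \emph{Mutual absolute continuity of harmonic and surface measures for H\"ormander type operators}, Proc. Sympos. Pure Math. 79 (2008).

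\bibitem{CLY1} V. Chousionis, S. Li, R. Young, \emph{The strong geometric lemma for intrinsic Lipschitz graphs in Heisenberg groups}, J. Reine Angew. Math. 784 (2022).

\bibitem{CLY2} V. Chousionis, S. Li, R. Young, \emph{The Riesz transform on intrinsic Lipschitz graphs in the Heisenberg group}, arXiv preprint (2022).

\bibitem{CF} R. Coifman, C. Fefferman, \emph{Weighted norm inequalities for maximal functions and singular integrals}, Studia Math. 51 (1974).

\bibitem{Dah} B. Dahlberg, \emph{Estimates of harmonic measure}, Arch. Rational Mech. Anal. 65 (1977).

\bibitem{DFM} G. David, J. Feneuil, S. Mayboroda, \emph{Dahlberg's theorem in higher co-dimension}, J. Funct. Anal. 276 (2019).

\bibitem{DJ} G. David, D. Jerison, \emph{Lipschitz approximation to hypersurfaces, harmonic measure, and singular integrals}, Indiana Univ. Math. J. 39 (1990).

\bibitem{FOR} K. F\"assler, T. Orponen, S. Rigot, \emph{Semmes surfaces and intrinsic Lipschitz graphs in the Heisenberg group}, Trans. Amer. Math. Soc. 373 (2020).

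\bibitem{Fen} J. Feneuil, \emph{Absolute continuity of the harmonic measure on low dimensional rectifiable sets}, J. Geom. Anal. 32 (2022).

\bibitem{FS} B. Franchi, R. Serapioni, \emph{Intrinsic Lipschitz graphs within Carnot groups}, J. Geom. Anal. 26 (2016).

\bibitem{GMT} J. Garnett, M. Mourgoglou, X. Tolsa, \emph{Uniform rectifiability from Carleson measure estimates and $\varepsilon$-approximability of bounded harmonic functions}, Duke Math. J. 167 (2018).

\bibitem{GN} N. Garofalo, D.-M. Nhieu, \emph{Isoperimetric and Sobolev inequalities for Carnot--Carath\'eodory spaces and the existence of minimal surfaces}, Comm. Pure Appl. Math. 49 (1996).

\bibitem{HM} S. Hofmann, J. M. Martell, \emph{Uniform rectifiability and harmonic measure I}, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014).

\bibitem{HK} T. Hyt\"onen, A. Kairema, \emph{Systems of dyadic cubes in a doubling metric space}, Colloq. Math. 126 (2012).

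\bibitem{Jer} D. Jerison, \emph{The Dirichlet problem for the Kohn Laplacian on the Heisenberg group, I}, J. Funct. Anal. 43 (1981).

\bibitem{KM} N. Kajino, M. Murugan, \emph{Heat kernel estimates for boundary traces of reflected diffusions on uniform domains}, arXiv preprint (2023).

\bibitem{KW} R. Kaufman, J.-M. Wu, \emph{Singularity of parabolic measures}, Compositio Math. 40 (1980).

\bibitem{KKPT} C. Kenig, B. Kirchheim, J. Pipher, T. Toro, \emph{Square functions and the $A_\infty$ property of elliptic measures}, J. Geom. Anal. 26 (2016).

\bibitem{KN} J. J. Kohn, L. Nirenberg, \emph{Non-coercive boundary value problems}, Comm. Pure Appl. Math. 18 (1965).

\bibitem{LNPV} E. Le Donne, L. Nalon, N. Paddeu, S. Verzellesi, \emph{Hypergenerated Carnot groups}, arXiv preprint (2025).

\bibitem{Led} M. Ledoux, \emph{On improved Sobolev embedding theorems}, Math. Res. Lett. 10 (2003).

\bibitem{LM} J. Lewis, M. Murray, \emph{The method of layer potentials for the heat equation in time-varying domains}, Mem. Amer. Math. Soc. 114 (1995).

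\bibitem{MM} R. Monti, D. Morbidelli, \emph{Regular domains in homogeneous groups}, Trans. Amer. Math. Soc. 357 (2005).

\bibitem{NY} A. Naor, R. Young, \emph{Foliated corona decompositions}, Acta Math. 229 (2022).

\bibitem{OV} T. Orponen, M. Villa, \emph{Sub-elliptic boundary value problems in flag domains}, Adv. Calc. Var. 16 (2023).

\bibitem{Sem} S. Semmes, \emph{Analysis vs. geometry on a class of rectifiable hypersurfaces in $\R^n$}, Indiana Univ. Math. J. 39 (1990).

\bibitem{VSC} N. Varopoulos, L. Saloff-Coste, T. Coulhon, \emph{Analysis and Geometry on Groups}, Cambridge University Press, 1992.

\end{thebibliography}

\end{document}
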